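\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\om{\omega}
\def\dom{\partial_\omega}

\begin{document}

\title[Fermi acceleration and Liouville frequencies]{Stability and
acceleration in the quasi-periodic Fermi--Ulam problem with Liouville
frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle bouncing between a fixed wall and a wall in analytic
quasi-periodic motion with frequency vector $\om\in\R^n$. For every $n$
we prove that the speed stays bounded if $|k\cdot\om|\ge\exp(-A|k|^A)$
for some $A$, a condition much weaker than those of Diophantine or Brjuno
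type. The same holds in Littlewood's problem for polynomial potentials.
We also prove that some arithmetic condition is necessary: for $n\ge2$,
a Baire generic analytic wall with generic frequencies drives some orbits
to infinite speed. Stability is obtained by a KAM scheme with an angle
dependent normal form, acceleration by a variational argument.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A point particle moves freely in the interval $0\le x\le p(t)$ and is
reflected elastically at both ends. Let $t_j$ be the times of its impacts
with the moving wall, and $v_j$ its speed between $t_j$ and $t_{j+1}$. As
long as the particle is faster than the wall,
\begin{equation}\label{FU}
v_j(t_{j+1}-t_j)=p(t_j)+p(t_{j+1}),\qquad v_j=v_{j-1}-2\dot p(t_j).
\end{equation}
An \emph{orbit} is a finite or infinite sequence $(t_j,v_j)$ satisfying
(\ref{FU}) with all $v_j>\sup|\dot p|$. It is \emph{escaping} if
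$v_j\to\infty$ as $j\to+\infty$. Ulam \cite{Ul} asked whether an
oscillating wall can accelerate the particle indefinitely. Slower motions
are irrelevant here, since an impact changes the speed by at most
$2\sup|\dot p|$. We shall use two hypotheses, in which
$\T^n=\R^n/2\pi\Z^n$ and $|k|=\sum|k_i|$.
\begin{itemize}
\item[A1] $p(t)=p_\theta(t):=P(\theta+\om t)$, where $P:\T^n\to(0,\infty)$
is real analytic, $\om\in\R^n$ and $\theta\in\T^n$.
\item[A2] There is an integer $A\ge1$, arbitrarily large, such that
$$
|k\cdot\om|\ge\exp(-A|k|^A)\qquad\text{for all }k\in\Z^n\setminus\{0\}.
$$
\end{itemize}

\begin{theorem}\label{stab}
Assume A1 and A2. For every $v$ there is $v'$, independent of $\theta$,
such that each orbit with $v_j\le v$ for some $j$ has $v_j\le v'$ for all
$j$.
\end{theorem}

Hypothesis A2 cannot be replaced by rational independence. For $\sigma>0$
let $\mathcal A_\sigma$ be the Banach algebra of real functions on $\T^n$
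with $\sum_k|P_k|e^{\sigma|k|}<\infty$, and $\mathcal A_\sigma^+$ the open
cone of its positive elements.

\begin{theorem}\label{acc}
Let $n\ge2$ and $\sigma>0$. There is a residual set of pairs
$(P,\om)\in\mathcal A^+_\sigma\times\R^n$ such that, for every
$\theta\in\T^n$, the wall $p_\theta$ has an escaping orbit.
\end{theorem}

Thus measure and category give opposite answers to Ulam's question.

\begin{corollary}\label{cor}
Let $n\ge2$. For each $P$ in a residual subset of $\mathcal A_\sigma^+$,
all orbits are bounded for Lebesgue almost every $\om$, while escaping
orbits exist for a residual set of $\om$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item For smooth periodic walls boundedness is classical \cite{Pu,LL}.
Zharnitsky \cite{Zh2} extended it to analytic quasi-periodic walls with
Diophantine frequencies. Without arithmetic assumptions, Kunze and Ortega
\cite{KO2} proved that for almost every $\theta$ the escaping orbits have
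measure zero; see also \cite{Do} for the background. Unbounded orbits
were known for periodic walls of low regularity \cite{Zh1} and for
specially built aperiodic ones \cite{KO1}. As far as we know, it was open
whether a smooth quasi-periodic wall can have even one unbounded orbit.
Theorem \ref{acc} answers this in the analytic class.
\item The idea behind Theorem \ref{stab} is taken from Bambusi and Graffi
\cite{BG}, who build on Kuksin \cite{Ku}. A part of the perturbation which
cannot be eliminated, but is integrable, is put in the normal form
together with its dependence on the angles. In \cite{BG} this part is the
diagonal of an operator, and the obstruction is its unboundedness. Here
it is the average over the phase of the particle, and the obstruction is
the smallness of $k\cdot\om$.
\item The proof of Theorem \ref{acc} adapts Mather's mechanism of
diffusion \cite{Ma}, in a form close to Bernard's \cite{Be}, and uses a
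convexity argument in the spirit of \cite{BC}. It gives neither a rate of
acceleration nor explicit frequencies. We do not determine the exact
arithmetic threshold between the two theorems.
\end{enumerate}
\end{remark}

The stability proof applies also to Littlewood's boundedness problem.

\begin{theorem}\label{litt}
Let $d\ge2$, let $a_1,\dots,a_{2d}$ be real analytic on $\T^n$ with
$a_{2d}>0$, and let $\om$ satisfy A2. Then every solution of
\begin{equation}\label{duff}
\ddot x+\sum_{j=1}^{2d}j\,a_j(\om t)\,x^{j-1}=0
\end{equation}
is global and satisfies $\sup_{t\in\R}(|x(t)|+|\dot x(t)|)<\infty$.
\end{theorem}

\begin{remark}
For Diophantine $\om$ such a result is due to Levi and Zehnder \cite{LZ}.
The closest earlier work is that of Wang and You \cite{WY}, who treat
\emph{two} frequencies which are not super-Liouvillean; this is A2 with
$n=2$. Angle dependent normal forms for two Liouville frequencies appear
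also in \cite{AFK,HY,KWYZ}, and the alternation of two kinds of steps in
our iteration follows \cite{KWYZ,WY}. These papers depend on continued
fractions, and the extensions to more frequencies known to us, such as
\cite{HWZ}, allow only one Liouville direction. Lemma \ref{arith} below
replaces continued fractions for every $n$, with no assumption on the
structure of the resonances.
\end{remark}

\section{The formal construction}

This section gives a common form to Theorems \ref{stab} and \ref{litt}
and outlines the method. One step of the scheme is estimated in Sect.~3
and iterated in Sect.~4. Theorem \ref{acc} is proved in Sect.~5, and
auxiliary results are collected in Sect.~6.

Both systems have a Hamiltonian
\begin{equation}\label{E}
E=Q(\theta)J^\beta+\sum_iR_i(\theta,\varphi)J^{\beta_i},\qquad
\theta=\theta_0+\om t,
\end{equation}
in canonical variables $\varphi\in\R/\Z$, $J>0$. The sum is finite,
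$\beta>1$, $0\le\beta_i<\beta$ and $Q>0$. The functions $Q,R_i$ are
holomorphic and bounded in a fixed strip around $\T^n$, and the $R_i$ are
continuous and piecewise smooth in $\varphi$.

For the bouncing particle, give the position a minus sign while the
particle travels towards the fixed wall. Between two impacts the signed
position then runs from $-p$ to $p$ with velocity $v_j$. Write it as
$2p(t)\varphi$ with $|\varphi|\le1/2$, identify $\varphi=\pm1/2$, and put
$J=4p^2\dot\varphi$. By (\ref{FU}) $J$ is continuous at the impacts, and
between them $\dot J=-4p\ddot p\varphi$. Hence
$$
E=\frac{J^2}{8p^2}+2p\ddot p\,\varphi^2,\qquad
\Big|\frac J{2p}-v_j\Big|\le\sup|\dot p| .
$$
For (\ref{duff}) put $\kappa=a_{2d}^{-1/(2d+2)}$, $x=\kappa x_1$,
$\dot x=x_2/\kappa$. The Hamiltonian becomes
$$
\kappa^{-2}\big(\tfrac12x_2^2+x_1^{2d}\big)-\frac{\dot\kappa}\kappa x_1x_2
+\sum_{j<2d}a_j\kappa^jx_1^j .
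$$
In the action-angle variables of $\frac12x_2^2+x_1^{2d}$, the coordinates
$x_1$ and $x_2$ equal $J^{1/(d+1)}$ and $J^{d/(d+1)}$ times smooth
functions of $\varphi$. This gives (\ref{E}) with $\beta=2d/(d+1)$.

For large $J$ one has $\dot\varphi=\partial_JE>0$. We can then solve
(\ref{E}) for $J$ and use $\varphi$ as the independent variable, which
gives $dt/d\varphi=\partial_EJ$ and $dE/d\varphi=-\partial_tJ$. Let
$\Lambda^{\beta-1}$ be a large integer and set $E=\Lambda^\beta y$,
$J=\Lambda H$, $\xi=\Lambda^{1-\beta}\varphi$. With
$\dom=\om\cdot\partial_\theta$ we obtain
\begin{equation}\label{ham}
\frac{d\theta}{d\xi}=\om\,\partial_yH,\qquad\frac{dy}{d\xi}=-\dom H .
\end{equation}
Here $H=H_\Lambda(y,\theta,\xi)$ is continuous and $1$-periodic in $\xi$.
By the implicit function theorem, each compact subset of
$(0,\infty)\times\T^n$ has a complex neighbourhood on which $H_\Lambda$ is
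holomorphic for large $\Lambda$ and
\begin{equation}\label{lim}
H_\Lambda\to H_\infty:=(y/Q(\theta))^{1/\beta}\qquad
\text{uniformly as }\Lambda\to\infty .
\end{equation}
We have to show that solutions of (\ref{ham}) cannot cross a fixed band
of values of $y$.

Suppose that $H=c(y)+f(y,\theta,\xi)$ with $f$ small. The elimination of
$f$ involves the divisors
$$
2\pi m+c'(y)\,k\cdot\om,\qquad m\in\Z,\quad k\in\Z^n .
$$
Those with $m\ne0$ are controlled by the choice of $y$, but those with
$m=0$ are not. We therefore keep all the harmonics with $m=0$. The normal
form $c(y)+Z(y,\theta)$ depends on the angles, but it is independent of
$\xi$, so its level sets are invariant graphs for every $\om$. While $Z$
is kept, the remainder can be made exponentially small.

The estimate of \cite{Ku} for homological equations with variable
coefficients needs a Diophantine $\om$, so we continue differently.
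Lemma \ref{arith} provides an order $K$ up to which the divisors
$k\cdot\om$ are far larger than the Fourier tail of the level sets. We
straighten the level sets up to this order. The change of variables may
be very large, but the exponential smallness compensates for it, and the
procedure can start again.

\section{Making the perturbation exponentially small}

In this section and the next $\om$ satisfies A2. For real $y_0$ let
$$
D(y_0;r,\sigma)=\{(y,\theta):\ |y-y_0|<r,\ |{\rm Im}\,\theta_i|<\sigma\}.
$$
A function of $(y,\theta,\xi)$ is \emph{admissible} if it is bounded,
continuous, holomorphic in $(y,\theta)$, $1$-periodic in $\xi$ and real
at real points. We write $\|\cdot\|$ for the sup norm and $T_L$ for the
truncation to the harmonics $|k|\le L$ in $\theta$. All changes of
variables will leave $\xi$ fixed and will be canonical in $(t,y)$ along
each line $\theta=\theta_0+\om t$.

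For large $X$, Lemma \ref{arith} gives an integer $K=K(X)$ with
\begin{equation}\label{K}
X^3\le K\le X^a,\qquad |k\cdot\om|\ge e^{-K/X^2}\quad\text{for }0<|k|\le K,
\end{equation}
where $a$ depends only on $n$ and $A$. Put
$$
b=8+(a+2)(n+2),\qquad X_+=\exp(KX^{-3/2})\ge\exp(X^{3/2}).
$$
A constant $B\ge3$ will be fixed in Lemma \ref{aver}. The notation
$u\preceq v$ means that $u\le X^Cv$ for all large $X$. Here and below $C$
depends only on $\om$, and in particular not on $B$.

An \emph{$X$-model} is a Hamiltonian $H=c(y)+f(y,\theta,\xi)$, with $c$
and $f$ admissible on some $D(y_0;1/X,1/X)$, such that
$$
X^{-1}\le|c'|,|c''|\le X,\qquad\|f\|\le X^{-B}.
$$
An \emph{$X$-normal form} is an admissible Hamiltonian $H$ together with
admissible functions $Y(z,\theta)$ and $c(z)$ on a domain
$D=D(z_0;r,1/(2X))$, $X^{-b}\le r\le1$, such that:
\begin{itemize}
\item[N1] the mean of $Y(z,\cdot)$ is $z$, $|Y-z|\le X^b$, and
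$\partial_zY\ge X^{-b}$ at real points;
\item[N2] $X^{-b}\le|c'|,|c''|\le X^b$;
\item[N3] if $(z,\theta)\in D$ and $|y-Y(z,\theta)|<r$, then $(y,\theta)$
lies in the domain of $H$ and
$$
|H(y,\theta,\xi)-c(z)|\le X^b|y-Y(z,\theta)|+2^{-K}.
$$
\end{itemize}
A \emph{passage} is a compact arc of a real solution of (\ref{ham}) which
joins two given graphs over $\T^n$, in either direction, and stays
between them. The graphs are $y=y_0\pm1/(2X)$ for a model, and
$y=Y(z_0\pm r/2,\theta)$ for a normal form.

\begin{lemma}\label{aver}
There is $B\ge3$ such that, for all large $X$, every $X$-model can be
transformed into an $X$-normal form. Each passage of the model contains
an arc which is transformed into a passage of the normal form.
\end{lemma}

\begin{proof}
Put $\epsilon=X^{-B}$, $L=KX^2$, $\gamma=X^{-5}L^{-n-1}$ and
$r_1=\gamma/(X^2L)$.

\emph{Choice of the centre.} Let $y$ be real with $|y-y_0|\le1/(8X)$, and
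let $|k|\le L$, $m\ne0$. The inequality
$|c'(y)k\cdot\om-2\pi m|<2\gamma$ forces $|k\cdot\om|\ge1/X$ and
$|m|\le CXL$. Since $|c''|\ge1/X$, it holds on a set of measure at most
$4\gamma X^2$. The union of these sets has measure at most
$C\gamma X^3L^{n+1}=CX^{-2}$, so we can choose $y_1$ outside it. For
complex $y$ with $|y-y_1|<r_1$ and for $|k|\le L$ we then have
\begin{equation}\label{nr}
{\rm dist}\big(c'(y)k\cdot\om,\ 2\pi\Z\setminus\{0\}\big)\ge\gamma,\qquad
|{\rm Im}\,c'(y)k\cdot\om|\le1 .
\end{equation}

\emph{Averaging} (compare \cite{Ne}). Let
$D_j=D(y_1;(1-\frac j{2K})r_1,(1-\frac j{2K})/X)$. For $0\le j\le K$ we
bring the Hamiltonian to the form
$$
H_j=c(y)+Z_j(y,\theta)+f_j(y,\theta,\xi)\quad\text{on }D_j,
$$
with $\|Z_j\|\le2(1-2^{-j})\epsilon$ and $\|f_j\|\le2^{-j}\epsilon$,
starting from $Z_0=0$, $f_0=f$. Let $\bar f_j$ be the mean of $f_j$ in
$\xi$, and put $F=T_L(f_j-\bar f_j)$. By (\ref{nr}) and Lemma \ref{hom}
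there is $S$ on $D_j$ with
$$
\partial_\xi S+c'(y)\dom S=F,\qquad\|S\|+\|F\|\preceq\|f_j\| .
$$
Let $\Phi^\tau$ be the Hamiltonian flow of $S$, with $\xi$ as a parameter.
The margins between $D_j$, $D_{j+1/2}$ and $D_{j+1}$ are at least
$X^{-C}$. Hence, by the Cauchy estimates, if $B$ is large and $|\tau|\le1$
then $\Phi^\tau$ maps $D_{j+1}$ into $D_{j+1/2}$ and moves points by
$\preceq\|f_j\|$. The map $\Phi^1$ turns $H_j$ into
$$
H_j\circ\Phi^1-\int_0^1(\partial_\xi S)\circ\Phi^\tau d\tau
=c+(Z_j+f_j)\circ\Phi^1-\int_0^1F\circ\Phi^\tau d\tau .
$$
This is $H_{j+1}$ with $Z_{j+1}=Z_j+\bar f_j$ and
\begin{align*}
f_{j+1}={}&(f_j-\bar f_j-F)+\big[(Z_j+f_j)\circ\Phi^1-(Z_j+f_j)\big]\\
&-\int_0^1(F\circ\Phi^\tau-F)\,d\tau .
\end{align*}
We bound the first term by (\ref{tail}) with $\delta=1/(2KX)$, and the
other two by the Cauchy estimates. This gives
$\|f_{j+1}\|\preceq(e^{-X/4}+\epsilon)\|f_j\|$ uniformly in $j$, which
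closes the induction for large $B$ and $X$. The total displacement in the
$K$ steps is $\preceq\epsilon$, hence less than $r_1/100$.

\emph{The level sets.} Let $(w,\theta)\in D(y_1;r_1/4,1/(2X))$. On the
circle $|y-w|=8X\epsilon$ one has $|c(y)-c(w)|\ge4\epsilon>\|Z_K\|$. By
Rouch\'e's theorem the equation $c(y)+Z_K(y,\theta)=c(w)$ has exactly one
root $y=Y_0(w,\theta)$ inside this circle, and $Y_0$ is admissible. Its
mean $z(w)$ over $\T^n$ satisfies $|z(w)-w|\le8X\epsilon$, so it has an
inverse $w(z)$ on $|z-y_1|<r_1/8$. Set
$$
Y(z,\theta)=Y_0(w(z),\theta),\quad c_+(z)=c(w(z)),\quad z_0=y_1,\quad
r=r_1/16\ge X^{-b}.
$$
For $|z-z_0|<r$, the functions $Y-z$ and $w-z$ and their first two
$z$-derivatives are $\preceq\epsilon$. So N1 and N2 hold for $Y,c_+$ if
$B$ is large. Property N3 holds for $H_K$ because
$c(Y)+Z_K(Y,\theta)=c_+(z)$, $\|f_K\|\le2^{-K}$, and
$|\partial_y(c+Z_K)|\le2X$ for $|y-y_1|<r_1/4$.

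Finally, a passage of the model contains an arc which crosses the band
$|y-y_1|\le r_1/4$. The inverse flows are defined on this arc, and its
image crosses the band $|y-y_1|\le r_1/5$. The latter contains both
graphs $Y(z_0\pm r/2,\cdot)$.
\end{proof}

From now on $B$ is fixed. The next step removes the dependence on the
angles which has been kept so far.

\begin{lemma}\label{stra}
For all large $X$, every $X$-normal form can be transformed into an
$X_+$-model. Each passage of the normal form contains an arc which is
transformed into a passage of the model.
\end{lemma}

\begin{proof}
Let $\tilde Y=T_KY$. By N1 and (\ref{tail}),
\begin{equation}\label{YY}
|Y-\tilde Y|\preceq e^{-K/(8X)}\qquad\text{on }D(z_0;r,1/(4X)).
\end{equation}
In particular $\partial_z\tilde Y\ge X^{-b}/2$ at real points with
$|z-z_0|\le r/2$. The function $\tilde Y-z$ has zero mean, so there is a
unique trigonometric polynomial $S(z,\cdot)$ of zero mean with
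$\dom S=\tilde Y-z$. By (\ref{K}), its derivatives of order at most three
on $D(z_0;r/2,1/(4X))$ are bounded by a number
$$
M=X^Ce^{K/X^2}\ge2X^b .
$$
Notice that $M^5\le X_+$ for large $X$. The generating function
$zt+S(z,\theta_0+\om t)$ defines the change of variables
\begin{equation}\label{chg}
y=\tilde Y(z,\theta),\qquad\phi=\theta+\om\,\partial_zS(z,\theta).
\end{equation}
To express $\theta$ in terms of $(z,\phi)$, put $\theta=\phi+\om w$ and
solve
$$
G(w):=w+\partial_zS(z,\phi+\om w)=0 .
$$
For real arguments $G'=\partial_z\tilde Y\ge1/M$. So there is a unique
real root $w(z,\phi)$, and (\ref{chg}) is a diffeomorphism for real
$|z-z_0|<r/2$.

Let $\phi_0$ be real, $w_0=w(z_0,\phi_0)$, and let $G'_0$ be the value of
$G'$ at this point. If $(z,\phi)$ lies in the complex polydisc of radius
$M^{-5}$ around $(z_0,\phi_0)$ and $|w-w_0|=M^{-5/2}$, Taylor's formula
gives
$$
|G(w)-G_0'(w-w_0)|\le CM^{-4}<M^{-7/2}\le|G_0'(w-w_0)| .
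$$
By Rouch\'e's theorem $w(z,\phi)$ extends holomorphically to the
polydisc, with $|w-w_0|<M^{-5/2}$. These extensions agree at real points,
hence on the overlaps. Thus $\theta(z,\phi)$ is holomorphic on
$D(z_0;1/X_+,1/X_+)$, and $|{\rm Im}\,\theta_i|<1/(4X)$ there.

The transformation does not depend on $\xi$, so the new Hamiltonian is
$H(\tilde Y(z,\theta),\theta,\xi)$ with $\theta=\theta(z,\phi)$. By N3 and
(\ref{YY}) it differs from $c(z)$ by at most
$$
X^Ce^{-K/(8X)}+2^{-K}\le\exp(-BKX^{-3/2})=X_+^{-B}.
$$
By N2 it is an $X_+$-model. By N1 and (\ref{YY}) the graphs
$\tilde Y(z_0\pm1/(2X_+),\cdot)$ lie between the graphs
$Y(z_0\pm r/2,\cdot)$, which proves the assertion on passages.
\end{proof}

\section{Iteration}

The changes of variables need not converge. It is enough to compare the
durations of passages.

\begin{proposition}\label{nopass}
There is $X_*$ such that for $X\ge X_*$ no $X$-normal form has a passage.
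\end{proposition}

\begin{proof}
Take $X_*$ so large that Lemmas \ref{aver} and \ref{stra} apply for
$X\ge X_*$. Suppose there is a passage, of duration $\Xi$ in the variable
$\xi$. Applying Lemmas \ref{stra} and \ref{aver} alternately, we obtain
$X_\nu$-models with $X_1=X_+$ and $X_{\nu+1}=(X_\nu)_+\to\infty$. Each has
a passage of duration at most $\Xi$. But in an $X_\nu$-model
$|dy/d\xi|=|\dom f|\le CX_\nu^{1-B}$, so a passage lasts at least
$X_\nu^{B-2}/C$. Since $B\ge3$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{stab} and \ref{litt}]
Let $\bar Q$ be the mean of $Q$, and set
$$
Y(z,\theta)=zQ(\theta)/\bar Q,\qquad c(z)=(z/\bar Q)^{1/\beta},\qquad z_0=1 .
$$
Then $H_\infty(Y(z,\theta),\theta)=c(z)$, and $c',c''$ do not vanish
because $\beta>1$. Fix a small $r>0$, and then $X\ge X_*$ so large that
N1 and N2 hold and that $H_\infty$ satisfies N3 without the term $2^{-K}$.
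By (\ref{lim}), $H_\Lambda$ is an $X$-normal form for all large $\Lambda$
with $\Lambda^{\beta-1}$ integer. By Proposition \ref{nopass}, no solution
joins the two regions
$$
E\le\Lambda^\beta\min Q/(2\bar Q),\qquad E\ge2\Lambda^\beta\max Q/\bar Q ,
$$
whatever $\theta_0$ is. Since $\Lambda$ is arbitrarily large and
$E\to\infty$ uniformly as $J\to\infty$, a bound on $J$ at one time gives a
bound at all times. By Sect.~2 this bounds $v_j$, respectively
$|x|+|\dot x|$.
\end{proof}

\section{Construction of escaping orbits}

We now drop A2. Fix an open ball
$\mathcal U\subset\mathcal A_\sigma^+\times\R^n$ and positive constants
such that $p_-\le P\le p_+$ and $|\dom P|\le\mu$ on $\mathcal U$. From now
on a \emph{wall} is a smooth function with $p_-\le p\le p_+$ and
$|\dot p|\le\mu$. For $t<t'$ put
$$
h(t,t')=\frac{(p(t)+p(t'))^2}{2(t'-t)},\qquad v=\frac{p(t)+p(t')}{t'-t}.
$$
With subscripts denoting partial derivatives,
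\begin{gather*}
h_1=v\dot p(t)+\frac{v^2}2,\qquad h_2=v\dot p(t')-\frac{v^2}2,\\
h_{12}=-\frac{(v+\dot p(t))(v-\dot p(t'))}{t'-t}.
\end{gather*}
Hence (\ref{FU}) is equivalent to
\begin{equation}\label{EL}
h_2(t_{j-1},t_j)+h_1(t_j,t_{j+1})=0 .
\end{equation}
Let $\Delta=p_-/(8\mu)$ and $I_0=8p_+^2/\Delta$. Then
\begin{equation}\label{twist}
v\ge8\mu,\quad h_1>0>h_2,\quad h_{12}<0\qquad\text{for }0<t'-t\le2\Delta .
\end{equation}

A \emph{barrier of level} $I\ge I_0$ for a wall is a function
$u:\R\to\R$ such that
\begin{equation}\label{bar}
u(t')-u(t)\le h(t,t')-I\qquad\text{for all }t<t',
\end{equation}
and such that for each $t$ there are $t^-<t<t^+$ with equality for the
pairs $(t^-,t)$ and $(t,t^+)$. By Lemma \ref{reg}, $g:t\mapsto t^+$ is an
increasing homeomorphism of $\R$ whose orbits solve (\ref{EL}). So a
barrier is an invariant curve, and its level plays the role of the
adiabatic invariant $2pv$. We call $I$ a \emph{complete level} of
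$(P,\om)$ if every wall $p_\theta$, $\theta\in\T^n$, has a barrier of
level $I$.

\begin{proposition}\label{climb}
Let $(P,\om)\in\mathcal U$ have rationally independent frequencies and no
complete level $I\ge2I_0$. Then every $p_\theta$ has an escaping orbit.
\end{proposition}

\begin{proof}
The translates of any $p_{\theta'}$ approximate all the walls $p_\theta$.
So by Lemma \ref{reg} no $p_{\theta'}$ has a barrier of level $I\ge2I_0$.

Fix $\theta$. Let $W:[0,\infty)\to[2I_0,\infty)$ be a nondecreasing, right
continuous step function whose jumps do not accumulate. For $t>0$ set
\begin{equation}\label{U}
U(t)=\min\sum_{j=0}^{N-1}\big(h(t_j,t_{j+1})-W(t_j)\big),
\end{equation}
the minimum being over all $N\ge1$ and all $0=t_0<\dots<t_N=t$. It is
attained, because $\sum h\ge2p_-^2N^2/t$, $h$ blows up on the diagonal,
and $-W$ is lower semicontinuous. If $W\le R$ and $t>\Delta$, Lemma
\ref{steps} shows that the last step of a minimizer has length in
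$[2p_-^2/R,\Delta]$. Moving only the last point, we see that $U$ is
Lipschitz on $(\Delta,\infty)$, with a constant depending only on
$R,p_\pm,\mu$. Define
$$
\mathcal D(s)=\inf_{s<t\le s+\Delta}\big[U(s)+h(s,t)-W(s)-U(t)\big]\ge0 .
$$
If $s$ is an interior point of a minimizer, then $\mathcal D(s)=0$.

\emph{Claim.} For each $R$ there is $\delta(R)>0$ such that, whenever $W$
equals a constant $I\le R$ on a half-line $[s_0,\infty)$, there is
$s\ge s_0+1$ with $\mathcal D(s)\ge\delta(R)$.

Otherwise there are weights $W_i$, equal to $I_i\le R$ on $[s_i,\infty)$,
with $\mathcal D_i<1/i$ on $[s_i+1,\infty)$. Put $\tau_i=s_i+i$. Along a
subsequence $I_i\to I$, $\theta+\om\tau_i\to\theta'$, and
$U_i(\tau_i+\cdot)-U_i(\tau_i)\to u$ locally uniformly. The limit
satisfies (\ref{bar}) for $p_{\theta'}$. The last steps of minimizers give
a point $t^-$ for every $t$. The bound on $\mathcal D_i$ gives a point
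$t^+$: along the almost optimal steps $h$ is bounded, so their lengths
stay away from zero. Thus $u$ is a barrier of level $I\ge2I_0$. This
contradiction proves the claim.

Start from $W\equiv2I_0$ and repeat the following operation. If $W=I$ on
$[s_0,\infty)$, take the point $s$ given by the claim with
$R=\lceil I\rceil$, and raise $W$ by $\delta(R)/2$ on $[s,\infty)$. This
does not change $U$ on $(0,s]$ and does not increase it elsewhere. So
afterwards $\mathcal D(s)\ge\delta(R)/2$, and the values of $\mathcal D$
at the earlier jumps do not decrease. The increments are bounded below
as long as $I$ is bounded. We obtain a weight with $W(t)\to\infty$ and
$\mathcal D>0$ at every jump.

For this weight no minimizer has an interior point at a jump. Hence all
minimizers satisfy (\ref{EL}) at their interior points. Let the endpoint
tend to infinity. By Lemma \ref{steps} and a diagonal argument, a
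subsequence of minimizers converges to a solution $(t_j)_{j\ge0}$ of
(\ref{EL}) with steps at most $\Delta$, with $t_j\to\infty$, and with
$t_{j+1}-t_j\le8p_+^2/W(t_j-1)$ for large $j$. This is an orbit, and
$v_j\ge2p_-/(t_{j+1}-t_j)\to\infty$.
\end{proof}

When $\om$ is a rational vector, each $p_\theta$ is periodic and has many
barriers. We show that their levels can be made not to match as $\theta$
varies.

\begin{proposition}\label{nowhere}
Let $n\ge2$ and $R\ge2I_0$. The set $\mathcal F_R$ of pairs in
$\mathcal U$ with a complete level in $[2I_0,R]$ is closed and nowhere
dense in $\mathcal U$.
\end{proposition}

\begin{proof}
Closedness follows from Lemma \ref{reg}. It remains to show the
following: if $\om\in\mathbb Q^n\setminus\{0\}$ and $\mathcal V$ is a
nonempty open set with $\mathcal V\times\{\om\}\subset\mathcal U$, then
$(P,\om)\notin\mathcal F_R$ for some $P\in\mathcal V$.

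Let $T$ be the minimal period of the flow $\theta+\om t$. Choose
$k,k'\in\Z^n$ and $\zeta\in\R^n$ with $k\cdot\om=0$, $k\cdot\zeta=1$ and
$k'\cdot\om=2\pi/T$. Consider the $T$-periodic walls
$$
p^s(t)=P(s\zeta+\om t),\qquad0\le s\le1 .
$$
All barriers below have levels in $[I_0,2R]$. For coprime $l,q\ge1$, an
\emph{$(l,q)$-cycle} is an orbit $t_j=g^j(t_0)$ of a barrier with
$t_{j+q}=t_j+lT$. A wall is \emph{regular} if, for each $(l,q)$, the
points of all its $(l,q)$-cycles form a finite set modulo $T$.

\emph{Step 1: there is $P\in\mathcal V$ such that all $p^s$ are regular.}
Fix $l,q$ and an integer $i\ge1$. Let $\mathcal E$ be the set of
$P\in\mathcal V$ for which some $p^s$ has three $(l,q)$-cycles whose
images in $\R/T\Z$ are at mutual distance at least $1/i$. It is closed in
$\mathcal V$ by Lemma \ref{reg}. We show that it has no interior.

Replace $P$ by $P+\chi(k'\cdot\theta)$, where $\chi$ ranges over a small
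ball in the space $\R^N$ of real trigonometric polynomials of degree at
most $2q$. Let $m(\chi,s)$ be the minimum of $\sum_{j=0}^{q-1}h(t_j,t_{j+1})$
over the compact set of sequences, taken modulo $T$, with $t_q=t_0+lT$
and steps in $[p_-^2/R,\Delta]$. (If this set is empty, so is
$\mathcal E$.) Every $(l,q)$-cycle is a minimizer. To see this, sum
(\ref{bar}) over many periods of the cycle and of a competitor, and use
that $u$ is Lipschitz.

The sums have bounded second derivatives in $(\chi,s)$. So $m$ is concave
up to a quadratic polynomial, and the gradient of the sum at each
minimizer is a supergradient of $m$. Its $\chi$-component is the
functional
$$
\chi_1\mapsto\sum_{j=0}^{q-1}(v_{j-1}+v_j)\,
\chi_1(s\,k'\cdot\zeta+2\pi t_j/T).
$$
Three cycles which are disjoint modulo $T$ give linearly independent
functionals, since some $\chi_1\ge0$ vanishes exactly at the points of
any two of them. The superdifferential then has dimension at least $2$.
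For a concave function on an open convex subset of $\R^{N+1}$, the points
where this happens form a set of Hausdorff dimension at most $N-1$
\cite{AAC}. The projection of this set on $\R^N$ has measure zero, so
$\mathcal E$ has no interior.

By Baire's theorem some $P\in\mathcal V$ avoids all the sets $\mathcal E$.
By Lemma \ref{per}, two $(l,q)$-cycles are equal or disjoint modulo $T$.
Hence each $p^s$ has at most two of them modulo $T$, and is regular. We
fix this $P$.

\emph{Step 2: if $I(s)$ is continuous on $[0,1]$ and each $p^s$ has a
barrier of level $I(s)$, then the rotation number $\rho(s)$ of these
barriers is constant on some interval.} By Lemma \ref{per}, $\rho(s)$ is
well defined, and by (\ref{rot}) and Lemma \ref{reg} it is continuous.
Suppose it is constant on no interval. Choose $lT/q$ strictly between two
of its values. The closures of the sets $\{\rho>lT/q\}$ and
$\{\rho<lT/q\}$ are nonempty and cover $[0,1]$, so they have a common
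point $s_*$. On the first set $g^q(t)>t+lT$ for all $t$, and on the second
$g^q(t)<t+lT$. By Lemma \ref{reg}, $p^{s_*}$ has two barriers of level
$I(s_*)$ with $g_-^q(t)\le t+lT\le g_+^q(t)$ for all $t$. This contradicts
Lemma \ref{per}(3).

\emph{Step 3: modulation of the wall.} For small $\eta\in\R^2$ put
$$
\psi(s)=\eta_1\cos s+\eta_2\sin s,\qquad
P_\eta(\theta)=e^{-\psi(k\cdot\theta)/2}P(\theta)\in\mathcal V .
$$
Along the line $s\zeta+\om t$ this multiplies $h$ by the constant
$e^{-\psi(s)}$. So if $I\in[2I_0,R]$ is a complete level of
$(P_\eta,\om)$, each $p^s$ has a barrier of level
$Ie^{\psi(s)}\in[I_0,2R]$. By Step 2 there are rational numbers
$s_1<s_2<s_3$ in $[0,1]$ such that
\begin{equation}\label{Gam}
\big(\log I+\psi(s_i)\big)_{i=1,2,3}\in\Gamma .
\end{equation}
Here $\Gamma\subset\R^3$ is the set of all triples of logarithms of levels
of barriers for $p^{s_1},p^{s_2},p^{s_3}$ with a common rotation number
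$\rho$. It does not depend on $\eta$.

By Lemma \ref{per}(2), only countably many points of $\Gamma$ have
$\rho/T$ rational, and the other points have distinct rotation numbers.
By Lemma \ref{per}(1), the difference of two of the latter has three
coordinates of the same sign. These points are therefore parametrized in
a Lipschitz way by the sum of their coordinates, and $\Gamma$ has
Hausdorff dimension at most $1$. The left side of (\ref{Gam}) is an
invertible linear function of $(\log I,\eta_1,\eta_2)$, since three points
of a circle are not collinear. There are countably many triples
$(s_1,s_2,s_3)$. Hence the small $\eta$ with $(P_\eta,\om)\in\mathcal F_R$
form a set of dimension at most $1$ in the plane, and any other small
$\eta$ gives the required wall.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acc} and Corollary \ref{cor}]
Remove from $\mathcal U$ the sets $\mathcal F_R$, $R$ integer, and the
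pairs with rationally dependent frequencies. By Proposition \ref{nowhere}
the remaining set is residual in $\mathcal U$, and Proposition
\ref{climb} applies to its elements. Countably many such balls cover
$\mathcal A_\sigma^+\times\R^n$, which proves the theorem. The corollary
follows from the Kuratowski--Ulam theorem and from Theorem \ref{stab},
because almost every $\om$ is Diophantine and so satisfies A2.
\end{proof}

\section{Technical Lemmas}

\begin{lemma}\label{arith}
Let $\om$ satisfy A2 and put $a=4(A+1)^{n-1}$. For all large $X$ there is
an integer $K$ satisfying (\ref{K}).
\end{lemma}

\begin{proof}
Let $K_1=\lceil X^3\rceil$ and $K_{i+1}=K_i^{A+1}$, so that $K_n\le X^a$.
If none of $K_1,\dots,K_n$ satisfies (\ref{K}), there are $k_i\in\Z^n$
with
$$
0<|k_i|\le K_i,\qquad|k_i\cdot\om|<e^{-K_i/X^2},\qquad i=1,\dots,n .
$$
If these vectors are linearly independent, Cramer's rule gives
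$|\om|\le CX^{an}e^{-X}$, which is false for large $X$. Otherwise let
$i<n$ be the largest index such that $k_i$ is a linear combination of
$k_{i+1},\dots,k_n$. The latter are independent integer vectors, so by
Cramer's rule the coefficients are at most $CX^{an}$ in modulus. Then
$$
\exp(-AK_i^A)\le|k_i\cdot\om|\le CX^{an}e^{-K_{i+1}/X^2}
\le CX^{an}\exp(-XK_i^A),
$$
which is again false for large $X$.
\end{proof}

\begin{lemma}\label{hom}
Let $f$ be admissible on $D(y_0;r,\sigma)$, and let $0<\delta<\sigma\le1$
and $L\ge1$. Then $\|T_Lf\|\le CL^n\|f\|$ and
\begin{equation}\label{tail}
|f-T_Lf|\le C\delta^{-n}e^{-\delta L/2}\|f\|\qquad
\text{on }D(y_0;r,\sigma-\delta).
\end{equation}
Suppose also that $f$ has zero mean in $\xi$, and that $c(y)$ is
admissible and satisfies (\ref{nr}) for $|y-y_0|<r$, $|k|\le L$, with
$\gamma\le1$. Then $\partial_\xi S+c'\dom S=T_Lf$ has an admissible
solution, of class $C^1$ in $\xi$, with $\|S\|\le CL^n\gamma^{-1}\|f\|$.
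\end{lemma}

\begin{proof}
The first two bounds follow from $|f_k|\le e^{-\sigma|k|}\|f\|$. For
$|k|\le L$ put $\lambda=c'(y)k\cdot\om$ and
$$
S_k(y,\xi)=\int_0^1\frac{e^{i\lambda\tau}-1}{e^{i\lambda}-1}\,
f_k(y,\xi+\tau)\,d\tau .
$$
The kernel has a removable singularity at $\lambda=0$, and by (\ref{nr})
it is bounded by $C/\gamma$. Since $f_k$ has zero mean,
$\partial_\xi S_k+i\lambda S_k=f_k$. Take $S=\sum S_ke^{ik\cdot\theta}$.
\end{proof}

The remaining lemmas use the notation of Sect.~5.

\begin{lemma}\label{steps}
Let $W\ge I_0$ be nondecreasing. Suppose that $t_0<\dots<t_N$ minimizes
the sum in (\ref{U}) among increasing sequences of any length with the
same endpoints. Then $t_{j+1}-t_j\le8p_+^2/W(t_j)\le\Delta$. For $0<j<N$,
both steps adjacent to $t_j$ have length at least $2p_-^2/W(t_j)$.
\end{lemma}

\begin{proof}
Inserting the midpoint of $[t_j,t_{j+1}]$ increases the sum by at most
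$8p_+^2/(t_{j+1}-t_j)-W(t_j)$. This number must be nonnegative, which is
the first bound. Deleting $t_j$ gives
$$
h(t_{j-1},t_j)+h(t_j,t_{j+1})-h(t_{j-1},t_{j+1})\le W(t_j).
$$
By (\ref{twist}), $h(t_{j-1},t_{j+1})$ is smaller than each of the first
two terms, so each of these is at most $W(t_j)$. Now use
$h(t,t')\ge2p_-^2/(t'-t)$.
\end{proof}

\begin{lemma}\label{reg}
For a barrier $u$ of level $I$ the points $t^\pm$ are unique, and
$g(t)=t^+$ is an increasing homeomorphism with
$2p_-^2/I\le g(t)-t\le\Delta$. The function $u$ is $C^1$ and Lipschitz,
and
\begin{equation}\label{du}
u'(t)=-h_1(t,g(t))=h_2(g^{-1}(t),t).
\end{equation}
In particular $g$ determines $I$. Suppose that walls $p_i$ converge
locally uniformly to a wall $p$, and have barriers of levels $I_i\to I$.
Then $p$ has a barrier of level $I$ whose map $g$ is the locally uniform
limit of a subsequence of the $g_i$.
\end{lemma}

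\begin{proof}
A pair with equality in (\ref{bar}) extends to a bi-infinite sequence of
such pairs. Summing (\ref{bar}) shows that its segments are minimizers
for $W\equiv I$, so Lemma \ref{steps} bounds the steps. At $t$, the
function $u$ is touched from above by $u(t^-)+h(t^-,\cdot)-I$ and from
below by $u(t^+)-h(\cdot,t^+)+I$. Hence it is differentiable, with
$u'(t)=h_2(t^-,t)=-h_1(t,t^+)$. Since $h_{12}<0$, the points $t^\pm$ are
unique. So $g$ is a bijection with closed graph and bounded displacement,
and therefore an increasing homeomorphism.

For the last assertion normalize $u_i(0)=0$. By (\ref{du}) the $u_i$ are
uniformly Lipschitz, so a subsequence converges locally uniformly. The
bounds on the steps allow us to pass to the limit in (\ref{bar}) and in
its cases of equality. The convergence of $g_i$ follows from the
uniqueness of $t^+$.
\end{proof}

We quote three facts from Aubry--Mather theory \cite[Sects.~3--5]{Ba}.
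Let $\tilde h\in C^2(\R^2)$ satisfy $\tilde h(t+T,t'+T)=\tilde h(t,t')$ and
$\sup\tilde h_{12}<0$. A sequence $(t_j)_{j\in\Z}$ is \emph{minimal} if
each of its segments minimizes $\sum\tilde h(t_j,t_{j+1})$ among segments
with the same length and endpoints.
\begin{itemize}
\item[M1] If two minimal sequences have $t_0=t_0'$ and $t_1<t_1'$, then
$t_j<t_j'$ for all $j\ge1$.
\item[M2] A minimal sequence has a rotation number $\rho$, with
$|t_j-t_0-j\rho|\le T$. For integers $l$ and $q\ge1$, the sign ($+$, $0$
or $-$) of $t_{j+q}-t_j-lT$ does not depend on $j$.
\item[M3] If $\rho/T$ is irrational, a minimal sequence is determined by
$\rho$ and $t_0$. If $\rho/T=l/q$ in lowest terms, it is determined by
$\rho$, $t_0$ and the sign in M2.
\end{itemize}

\begin{lemma}\label{per}
Consider a $T$-periodic wall and its barriers with levels in $[I_0,2R]$.
Each barrier has a rotation number $\rho$, with
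\begin{equation}\label{rot}
|g^j(t)-t-j\rho|\le T .
\end{equation}
If $q\rho\ne lT$, then $g^q(t)-t-lT$ has the sign of $q\rho-lT$. Two
$(l,q)$-cycles are equal or disjoint modulo $T$. Moreover:
\begin{enumerate}
\item If two barriers have $\rho<\tilde\rho$, their levels satisfy
$I>\tilde I$.
\item If $\rho/T$ is irrational, at most one level has rotation number
$\rho$. If $\rho/T$ is rational and the wall is regular, finitely many do.
\item If the wall is regular, there are no barriers $u_\pm$ of the same
level with $g_-^q(t)\le t+lT\le g_+^q(t)$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
All steps lie in the strip $p_-^2/R\le t'-t\le\Delta$. Extend $h_{12}$
from this strip to a smooth function on $\R^2$ with negative supremum,
invariant under translation by $(T,T)$. Let $\tilde h$ have this function
as mixed derivative, and the Cauchy data of $h$ on the line
$t'=t+\Delta$. Then $\tilde h$ is as above and equals $h$ in the strip.

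By (\ref{du}), the $t'$-derivative of $\tilde h(t,t')-I-u(t')+u(t)$ is
$\tilde h_2(t,t')-\tilde h_2(g^{-1}(t'),t')$, which has the sign of
$t'-g(t)$. So this function is nonnegative and vanishes for $t'=g(t)$.
Hence the orbits of $g$ are minimal. They interlace, so they have the
same rotation number. The first assertions now follow from M2 and M3.

(1) If $g(t)=\tilde g(t)$ at some point, then by (\ref{du}) and
(\ref{twist}) the two maps have a common orbit, and $\rho=\tilde\rho$.
Hence $g<\tilde g$ everywhere, and $u'<\tilde u'$ by (\ref{du}). Therefore
$$
h(t,g(t))-I=u(g(t))-u(t)<\tilde u(g(t))-\tilde u(t)\le h(t,g(t))-\tilde I .
$$

(2) In the irrational case $\rho$ determines $g$ by M3. Let $\rho/T=l/q$.
By M2 the zeros of $g^q(t)-t-lT$ in $[0,\Delta]$ lie on cycles, hence in a
finite set independent of the barrier. So there are finitely many
possibilities for the sign of this function on $[0,\Delta]$. Every orbit
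of $g$ meets $[0,\Delta]$, so by M3 this sign determines $g$, and hence
the level.

(3) Suppose such barriers exist. By M1, $g_+(t)<g_-(t)$ would imply
$g_+^q(t)<g_-^q(t)$. So $g_+\ge g_-$ and $u_+'\ge u_-'$ everywhere. Since
the levels are equal, (\ref{bar}) gives
$$
\int_t^{g_-(t)}(u_+'-u_-')\le0\qquad\text{for all }t .
$$
Thus $u_+'=u_-'$ and $g_+=g_-$. Then $g_+^q(t)=t+lT$ for all $t$, so the
wall is not regular.
\end{proof}

\end{document}
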